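\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title{Convergence of the Abelian Sandpile to the Critical State}
\author{Claude}
\date{Autonomous unpublished manuscript}


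\begin{abstract}
The Abelian sandpile grown from $n$ chips at the origin of $\Z^d$, $d\geq2$, has a limit at the scale $n^{1/d}$. We prove that it has a limit at every scale $n^\alpha$ with $0<\alpha<1/d$, and that its local statistics undergo a transition at each of the exponents $\frac1{d+1},\frac1{d+2},\dots$. As $\alpha\to0$, these statistics converge to the stationary state of the randomly driven model of Bak, Tang and Wiesenfeld. In the plane, for example, the density tends to $17/8$. The sandpile thus reaches its critical state without any randomness. The same holds in a finite box driven at its center, from an arbitrary initial configuration, at most times on any superpolynomial time scale.
\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

In the Abelian sandpile, finitely many chips lie on the sites of $\Z^d$, where $d\geq2$. A site holding $2d$ or more of them may \emph{topple}, passing one chip to each neighbor. Toppling ends after finitely many steps. The stable configuration that remains and the \emph{odometer}, which records how often each site toppled, are the same for every order of toppling \cite{Dhar}. We write $s_n$ and $u_n$ for the stable configuration and the odometer produced by $n$ chips at the origin.

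The model is known for two phenomena, which have been studied by separate methods. The first is the self-organized criticality for which it was invented \cite{BTW}. Add chips at \emph{random} sites of a box, and discard those that fall out. The stationary law of this Markov chain is uniform on the recurrent configurations \cite{Dhar}. Here $\sigma:E\to\{0,\dots,2d-1\}$ is \emph{recurrent} if every finite nonempty $F\subseteq E$ contains a site $x$ with at most $\sigma(x)$ neighbors in $F$. As the box grows, these laws converge to a measure $\mu$ on $\{0,\dots,2d-1\}^{\Z^d}$ \cite{Athreya-Jarai,Jarai-Werning}, which we call the \emph{critical state}. Let $\zeta$ be its mean height. For $d=2$ the height probabilities are known exactly and $\zeta=17/8$ \cite{Priezzhev,PPR,Kenyon-Wilson}.

The second phenomenon is the formation of patterns in the \emph{deterministic} pile $s_n$. Pegden and Smart \cite{PS} proved that $s_n(n^{1/d}x)$ converges weakly-$*$ to a function $s_\infty$. In the plane, the equation for this limit is described by an Apollonian circle packing \cite{LPS1,LPS2}, its periodic patterns are stable \cite{PS2}, and the limiting boundary contains straight segments \cite{Kalinin}. These results concern distances of order $n^{1/d}$ from the source, where the pile looks nothing like a sample from $\mu$. All smaller distances collapse to one singular point of the limit. We describe what lies inside this point, and find the critical state there.

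At distance $r=n^\alpha$ from the origin, the odometer varies by an amount of order $r^\kappa$, where
\begin{equation*}
\kappa:=\alpha^{-1}+2-d .
\end{equation*}
The theorem of \cite{PS} is the case $\kappa=2$. We treat every $\kappa>2$.

\begin{theorem}
\label{main}
For every $0<\alpha<1/d$, the rescaled sandpiles $s_n(n^\alpha x)$ converge weakly-$*$ to a function $s^\alpha\in L^\infty(\R^d)$ as $n\to\infty$. Moreover:
\begin{enumerate}
\item For $2<\kappa<3$, the limit does not depend on $\alpha$, is homogeneous of degree zero, and is the weak-$*$ limit of $s_\infty(\ep x)$ as $\ep\to0$.
\item For $m<\kappa<m+1$ with $m\geq3$ an integer, the limit is a constant $\zeta_m$ depending only on $m$ and $d$.
\item $\|s^\alpha-\zeta\|_{L^\infty}\to0$ as $\alpha\to0$.
\end{enumerate}
\end{theorem}

\noindent Theorem \ref{converge} describes the limit at integer values of $\kappa$ as well.

Weak-$*$ convergence records only the local average of the heights. To record the frequency of every finite pattern, let $\square_r:=\Z^d\cap(-r,r)^d$ and consider the empirical measure
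\begin{equation*}
\EE_r(\sigma):=\frac1{|\square_r|}\sum_{x\in\square_r}\delta_{\sigma(x+\cdot)} .
\end{equation*}
Fix a metric $\dist$ for the weak convergence of probability measures on configurations.

\begin{theorem}
\label{critical}
The single-source sandpile satisfies
\begin{equation*}
\lim_{\alpha\to0}\ \limsup_{n\to\infty}\ \dist\big(\EE_{n^\alpha}(s_n),\mu\big)=0 .
\end{equation*}
For fixed $0<\alpha<1/d$, on the other hand, every limit point of $\EE_{n^\alpha}(s_n)$ has zero entropy and differs from $\mu$. Limit points belonging to different values of $\lfloor\kappa\rfloor$ are mutually singular.
\end{theorem}

Every pattern on a cube inside the toppled region is recurrent. Since $\mu$ charges all such patterns (Lemma \ref{support}), we obtain a converse: \emph{each recurrent pattern on a cube occurs in $s_n$ for all large $n$.} The theorem also covers avalanches. Whether an extra chip causes more than a given number of topplings is a local event, so the avalanche sizes in the core of $s_n$ have, in the same double limit, the law they have under $\mu$.

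If we give up a vanishing fraction of the values of $n$, we can reach all subpolynomial scales and start from any configuration. We can also treat the finite box. Write $\Stab$ for stabilization in $\Z^d$, and $\Stab_r$ for stabilization in which chips outside $\square_r$ are discarded.

\begin{theorem}
\label{driven}
Let $r=r_N$ be integers with $r\to\infty$ and $\log r/\log N\to0$, and let $\eta_N:\Z^d\to\N$ be arbitrary finitely supported configurations. Then
\begin{equation*}
\frac1N\sum_{n=1}^N\dist\big(\EE_r(\Stab(\eta_N+n\delta_0)),\mu\big)\to0\quad\mbox{as }N\to\infty,
\end{equation*}
and the same holds with $\Stab_r$ in place of $\Stab$.
\end{theorem}

The box driven at its center is the deterministic automaton of Wiesenfeld, Theiler and McNamara \cite{WTM}, who concluded from simulations in 1990 that criticality does not require random driving. Started from the empty box it visits only symmetric configurations, an exponentially small fraction of the recurrent ones, so the usual argument for stationarity says nothing about it. Theorem \ref{driven} shows that all of its limit cycles have asymptotically the local statistics of $\mu$. The superpolynomial time scale is needed (Remark \ref{sharp}). The sandpile can remember its initial state \cite{FLW}, and the earlier theorems we know in which it forgets use random driving \cite{Levine,HJL}.

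\bigskip

Our proofs begin from the fact that the odometer is an integer. Let $G$ be the lattice Green's function. Then $u_n=nG-G*s_n$, and therefore
\begin{equation*}
G*s_n\equiv nG\pmod 1 .
\end{equation*}
We call this function modulo one the \emph{phase}. Harmonic functions modulo one were related to the critical state by Schmidt and Verbitskiy \cite{SV} and used to study mixing in \cite{HJL}. Experiments with polynomial ones appear in \cite{Lang-Shkolnikov}. Near a typical site at distance $n^\alpha$, the phase is close to a harmonic polynomial of degree $\lfloor\kappa\rfloor$ whose lower coefficients are equidistributed. This gives limits along subsequences.

To show that the density is the same along all subsequences, we use that the law of the phase is unchanged by adding a \emph{real} harmonic quadratic. Two limits with different densities can then be coupled so that their odometers differ by an integer function with a strict minimum, and the least action principle of \cite{FLP} forbids this. When $\kappa<3$ the two limits live on different scales, and we compare them by the approximation lemma of \cite{PS}. The closest earlier result of this kind is Bou-Rabee's homogenization theorem for stationary backgrounds \cite{Bou-Rabee}.

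When $\kappa$ is large, the phase is uniformly distributed on a large cube of side $L$. It does not determine the chips in the cube, but it leaves only $\exp(O(L^{d-1}\log L))$ possibilities. We show that the recurrent configurations with atypical statistics form a fraction at most $e^{-cL^d}$ of the total. For most phases, then, \emph{every} possibility is typical, and it does not matter which one the dynamics selects.

\section{Preliminaries}
\label{preliminaries}

\subsection{Notation}

We write $\Delta^1u(x):=\sum_{y\sim x}(u(y)-u(x))$, and call a lattice function \emph{harmonic} where $\Delta^1u=0$. Let $\nabla_ju(x):=u(x+e_j)-u(x)$, with $\nabla^\beta$ defined for multi-indices $\beta$ as usual. The lattice Hessian $\nabla^2u$ has off-diagonal entries $\nabla_j\nabla_lu$ and centered second differences on the diagonal, so that its trace is $\Delta^1u$. Continuum derivatives are written $D$ and $\Delta$. For $E\subseteq\Z^d$, let $\partial E$ be the set of sites outside $E$ with a neighbor in $E$, and let $\bar E:=E\cup\partial E$. Throughout, $\Lambda:=\{1,\dots,L\}^d$.

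We write $\lfloor x\rceil$ for the nearest lattice point to $x$ and extend lattice functions to $\R^d$ by $u(x):=u(\lfloor x\rceil)$. We set $\T:=\R/\Z$ and $\ee(t):=e^{2\pi it}$. Note that every traceless symmetric integer matrix $N$ is the Hessian of the integer-valued harmonic polynomial
\begin{equation}
\label{integer}
\sum_{j<l}N_{jl}x_jx_l+\frac12\sum_jN_{jj}x_j(x_j+1).
\end{equation}

\subsection{The Laplacian}

Let $G$ be the Green's function of $\Z^d$ (a multiple of the potential kernel if $d=2$), normalized by $\Delta^1G=-\delta_0$. Let $G_r$ be the Dirichlet Green's function of $\square_r$. Their continuum analogues with pole at the origin are $\Phi$, for $\R^d$, and $\Phi_\square$, for $(-1,1)^d$. The following facts are standard; see \cite[Chapters 4 and 6]{Lawler-Limic}.

\begin{proposition}
\label{facts}
\begin{enumerate}
\item For $|\beta|\geq1$, $|\nabla^\beta G(x)|\leq C_\beta(1+|x|)^{2-d-|\beta|}$. As $r\to\infty$, $r^{d-2}G(rx)\to\Phi(x)$ up to additive constants and $r^{d-2}G_r(rx,0)\to\Phi_\square(x)$, locally uniformly away from the origin.
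\item If $g$ is harmonic in $B_r(x)$, then $|\nabla^\beta g(x)|\leq C_\beta r^{-|\beta|}\osc g$ for $|\beta|\geq1$. If $g_i$ are harmonic, $r_i\to\infty$, and $g_i(r_ix)\to H(x)$ locally uniformly in an open set, then $r_i^{|\beta|}(\nabla^\beta g_i)(r_ix)\to D^\beta H(x)$ locally uniformly there.
\item If $|\Delta^1w_i|\leq C$, $\ell_i\to\infty$, and the functions $\ell_i^{-2}w_i(\ell_iy)$ are bounded in $L^2(B_2)$, then a subsequence of them converges uniformly on $B_1$. The same holds for functions on $\R^d$ with bounded Laplacian.
\end{enumerate}
\end{proposition}

We need two ways of approximating a function with bounded Laplacian by a quadratic.

\begin{lemma}
\label{quadratic}
There is a $C_0=C_0(d)$ with the following property. Suppose $\sigma:\Z^d\to[0,2d]$ is finitely supported, and $h$ is harmonic with third differences at most $1/L$ on $[-3L,3L]^d$. Then $w:=h-G*\sigma$ satisfies $\osc_{\bar\Lambda}(w-q)\leq C_0L^2$ for some integer-valued harmonic polynomial $q$.
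\end{lemma}

\begin{proof}
By Proposition \ref{facts}(1), the part of $\sigma$ in $[-6L,6L]^d$ contributes a function with gradient $O(L)$. The rest of $w$ is harmonic on $[-3L,3L]^d$ and has third differences $O(1/L)$ there. On $\bar\Lambda$ it is therefore within $O(L^2)$ of a quadratic with traceless Hessian. Rounding this quadratic to the sum of \eqref{integer}, an integer linear function and a constant costs another $O(L^2)$.
\end{proof}

\begin{lemma}
\label{growth}
Let $w$ be a random function on $\Z^d$ or $\R^d$ whose law, modulo affine functions, is stationary and ergodic. Suppose that its Laplacian is bounded and that its Hessian has a finite second moment and mean $A$. Then, almost surely,
\begin{equation*}
\inf_{l\ \mathrm{affine}}\ \sup_{B_L}\,\big|w(x)-l(x)-\tfrac12x^tAx\big|=o(L^2)\quad\mbox{as }L\to\infty.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $A=0$. By the ergodic theorem, the Hessians of $L^{-2}w(Ly)$ are bounded in $L^2_{loc}$ and converge weakly to zero. By the Poincar\'e inequality, these functions are bounded in $L^2(B_2)$ after subtracting affine functions. They are then precompact by Proposition \ref{facts}(3), and every limit is affine.
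\end{proof}

\subsection{Recurrent configurations}

The least action principle \cite{FLP} says that the odometer is the smallest nonnegative integer function whose topplings leave at most $2d-1$ chips everywhere. It follows that the odometer is monotone in the initial configuration. It also follows that the final configuration is recurrent on the set of toppled sites, since the odometer could be lowered by one on any set $F$ violating the definition. We use recurrence through a minimum principle.

\begin{proposition}
\label{minimum}
Suppose $\sigma$ is recurrent on a finite set $E$, and $v:\bar E\to\Z$ satisfies $\Delta^1v\leq2d-1-\sigma$ in $E$. Then $\min_Ev\geq\min_{\partial E}v$.
\end{proposition}

\begin{proof}
Otherwise the set $F$ of minimizers of $v$ lies in $E$. A site $x\in F$ with $j$ neighbors in $F$ has $\Delta^1v(x)\geq2d-j$, so $\sigma(x)<j$. This contradicts recurrence.
\end{proof}

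Call $V\in C(\R^d)$ a \emph{solution} if it is the locally uniform limit of $\ell_i^{-2}v_i(\ell_iy)$, where $\ell_i\to\infty$, the $v_i$ are integer-valued, and, for each $R$, $\Delta^1v_i$ is a recurrent configuration on $B_{R\ell_i}$ for large $i$. The set of solutions is closed. It is preserved by the rescaling $t^{-2}V(ty)$, by adding affine functions, and by adding $\frac12y^tNy$ with $N$ as in \eqref{integer}. The next result is the uniqueness argument of Pegden and Smart.

\begin{proposition}[\cite{PS}]
\label{compare}
If $V$ and $V'$ are solutions, then the minimum of $V-V'$ over any closed ball is attained on its boundary.
\end{proposition}

\begin{proof}
Both functions have bounded Laplacian. If the claim fails, then \cite[Propositions 2.4 and 2.5]{PS} give an $\ep>0$ and a point $y$ at which both are twice differentiable and $D^2V(y)\geq D^2V'(y)+2\ep I$. By \cite[Lemma 4.1]{PS}, whose proof uses the approximations of $V$ only near $y$, there is a $v:\Z^d\to\Z$ with
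\begin{equation*}
\Delta^1v\leq2d-1\quad\mbox{and}\quad v(x)\geq\tfrac12x^t(D^2V(y)-\ep I)x .
\end{equation*}
Let $v_i'$ and $\ell_i$ approximate $V'$. For small $\delta>0$ and large $i$, the integer function $v(x)+\lfloor\ell_iDV'(y)\rceil\cdot x-v_i'(\lfloor\ell_iy\rceil+x)$ is smaller at $0$ than anywhere on the boundary of $\Z^d\cap B_{\delta\ell_i}$. This contradicts Proposition \ref{minimum}.
\end{proof}

\subsection{Harmonic polynomials modulo one}

The harmonic polynomials of degree at most $m$ form a finite-dimensional space defined over the rationals, in which the integer-valued ones are a full lattice. Their reductions modulo one therefore form a torus $\HH_m\subseteq\T^{\Z^d}$.

We regard a finitely supported $f:\Z^d\to\R$ as the difference operator $fg(x):=\sum_yf(y)g(x+y)$, and write $f\cdot g:=fg(0)$. The characters of $\T^{\Z^d}$ are the maps $\xi\mapsto\ee(f\cdot\xi)$ with $f$ integer-valued. The \emph{order} of $f$ is the least degree of a harmonic polynomial $P$ with $f\cdot P\neq0$, or $\infty$ if there is none. Thus the annihilator of $\HH_m$ consists of the integer $f$ of order greater than $m$.

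Let $\mm$ be the ideal generated by $\nabla_1,\dots,\nabla_d$ in the ring of real difference operators. The quotient by $\mm^j$ is dual to the polynomials of degree less than $j$. Hence $f$ has order at least $j$ if and only if $f\in(\Delta^1)+\mm^j$. In that case
\begin{equation}
\label{symbol}
f\in S(\nabla)+(\Delta^1)+\mm^{j+1}
\end{equation}
for a homogeneous polynomial $S(z)$ of degree $j$. The graded ring of $\mm$ is the polynomial ring $\R[z]$, and the leading term of $\Delta^1$ is $|z|^2$. So the order is exactly $j$ if and only if $|z|^2$ does not divide $S$. We then call $S=S_f$ the \emph{symbol} of $f$; it is unique modulo $|z|^2$. Since $|z|^2$ is prime in $\R[z]$, differencing $f$ along $he_1$, with $h\neq0$, raises its order by exactly one and multiplies its symbol by $hz_1$.

Let $\HH(\Lambda)$ be the compact group of $\xi\in\T^{\bar\Lambda}$ with $\Delta^1\xi=0$ in $\Lambda$. The following is a form of Heilbronn's interpolation theorem \cite{Heilbronn}.

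\begin{lemma}
\label{onto}
An integer $f$ supported in $\bar\Lambda$ and nontrivial on $\HH(\Lambda)$ has finite order. Consequently, the restriction map $\HH_k\to\HH(\Lambda)$ is onto for large $k$.
\end{lemma}

\begin{proof}
Consider the map $P\mapsto(P,\nabla_dP)|_{x_d=0}$, from harmonic polynomials of degree at most $k$ to pairs of polynomials of degrees at most $k$ and $k-1$. It is injective, and hence onto by counting dimensions. So harmonic polynomials take arbitrary values on any finite subset of the two layers $x_d\in\{0,1\}$.

By division, $f=f'\Delta^1+f''$ with $f',f''$ integer and $f''$ supported on these layers. If $f$ has infinite order, then $f''=0$. Comparing the extreme coordinates of the supports shows that $f'$ is supported in $\Lambda$, so $f$ is trivial on $\HH(\Lambda)$.

It follows that the images of the $\HH_k$ have dense union in $\HH(\Lambda)$. They are increasing tori of bounded dimension, so they are eventually constant.
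\end{proof}

\section{Convergence along subsequences}
\label{subsequences}

We treat the infinite lattice and the box together. A harmonic function $H$ on a connected open set $U\subseteq\R^d$ is \emph{nondegenerate} if $S(D)H\not\equiv0$ for each homogeneous polynomial $S$ not divisible by $|z|^2$. Applying this to $z_1S$, we see that $S(D)H$ is then a nonconstant analytic function, so its level sets have measure zero.

Consider functions $u_i:\Z^d\to\Z$, stable configurations $s_i$, scales $r_i\to\infty$, and amplitudes $\lambda_i>0$. We call the sequence \emph{admissible}, with nondegenerate profile $H$, if the following hold.
\begin{enumerate}
\item[(A1)] For each compact $K\subseteq U$ and large $i$, the configuration $s_i$ is recurrent and equal to $\Delta^1u_i$ on $\Z^d\cap r_iK$.
\item[(A2)] $\lambda_i^{-1}u_i(r_ix)\to H(x)$ locally uniformly in $U$, up to additive constants.
\item[(A3)] $\lambda_i/r_i^k\to\infty$ and $\lambda_i/r_i^{k+1}\to c$, for an integer $k\geq2$ and some $c\in\{0,1\}$.
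\end{enumerate}
The \emph{degree} of the sequence is $m:=k+c$. If $\lambda_i/r_i^\kappa\to1$ for some $\kappa>2$, then (A3) holds with $m=\lfloor\kappa\rfloor$, and $c=1$ exactly when $\kappa$ is an integer.

\begin{lemma}
\label{examples}
Suppose $r\to\infty$ and $n/r^d\to\infty$, and set $\lambda:=nr^{2-d}$. Then $s_n$ and its odometer satisfy {\rm(A1)} and {\rm(A2)} with $H=\Phi$ on $\R^d\setminus\{0\}$. For integer $r$, so do $\Stab_r(n\delta_0)$ and its odometer, with $H=\Phi_\square$ on $(-1,1)^d\setminus\{0\}$. Both profiles are nondegenerate.
\end{lemma}

\begin{proof}
Since $u_n$ is finitely supported, $u_n=nG-G*s_n$. As $s_n$ is bounded and has mass $n$, Proposition \ref{facts}(1) gives $|\nabla G*s_n|\leq Cn^{1/d}$. Thus $G*s_n$ oscillates by $O(n^{1/d}r)=o(\lambda)$ on balls of radius $O(r)$, and (A2) follows. In the box, the corresponding term is $O(r^2)=o(\lambda)$.

Given a compact $K\subseteq U$, choose $y\in U$ with $H(y)<\min_KH$. By (A2), the odometer on $rK$ eventually exceeds its value at $ry$, so it is positive. This gives (A1).

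If $S(D)H$ vanishes off the origin, then it equals $S'(D)\delta_0$ as a distribution, for some polynomial $S'$. Applying $\Delta$ gives $-S=|z|^2S'$.
\end{proof}

Now fix an admissible sequence and a probability density $\varphi\in C_0^\infty(U)$. We view the sandpile from the random site
\begin{equation*}
x_i:=\lfloor r_iX\rceil,\quad\mbox{where $X$ has density $\varphi$.}
\end{equation*}
Shifting $x_i$ by $o(r_i)$ changes its law by $o(1)$ in total variation. Choose a compact $K\subseteq U$ whose interior contains the support of $\varphi$, and define
\begin{equation*}
\sigma_i:=s_i1_{r_iK},\qquad w_i:=-G*\sigma_i,\qquad g_i:=u_i-w_i .
\end{equation*}
Then $g_i$ is harmonic on $r_iK$. Since $|\nabla w_i|\leq Cr_i$ and $r_i^2=o(\lambda_i)$, it satisfies (A2) on $K$. By Proposition \ref{facts}(2) and \eqref{symbol}, each $f$ of finite order $j\geq1$ satisfies
\begin{equation}
\label{taylor}
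fg_i(x)=\lambda_ir_i^{-j}\big(S_f(D)H(x/r_i)+o(1)\big),
\end{equation}
uniformly for $x/r_i$ near the support of $\varphi$. Moreover, Plancherel's theorem gives $\|\nabla^2w_i\|_{\ell^2}\leq C\|\sigma_i\|_{\ell^2}$, so that
\begin{equation}
\label{hessian}
\E|\nabla^2w_i(x_i+y)|^2\leq C\quad\mbox{for all $i$ and $y$.}
\end{equation}
The phase seen from $x_i$ is
\begin{equation*}
\xi_i:=g_i(x_i+\cdot)\equiv-w_i(x_i+\cdot)\pmod1 .
\end{equation*}

\begin{lemma}
\label{phase}
The pair $(X,\xi_i)$ converges in law to $(X,\xi)$, where, given $X$, the phase $\xi$ is uniform on a coset of $\HH_k$ in $\HH_{k+1}$. If $c=0$, this coset is $\HH_k$. If $c=1$, it is the coset $a(X)$ on which $f\cdot\xi\equiv S_f(D)H(X)$ for all integer $f$ of order $k+1$.
\end{lemma}

\begin{proof}
Let $f$ be integer-valued and set $F_i:=fg_i$. If the order of $f$ exceeds $k+1$, then $F_i(x_i)\to0$. If it equals $k+1$, then $F_i(x_i)\to cS_f(D)H(X)$. Since $\varphi$ is arbitrary, it remains to show that $\E\,\ee(F_i(x_i))\to0$ when the order is at most $k$.

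We use van der Corput's method. For fixed $J$ and integers $b_i=o(r_i)$, the approximate shift invariance of $x_i$ and the Cauchy--Schwarz inequality give
\begin{equation}
\label{vdc}
|\E\,\ee(F_i(x_i))|^2\leq\E\Big|\frac1J\sum_{h=1}^J\ee(F_i(x_i+hb_ie_1))\Big|^2+o(1).
\end{equation}
Suppose first that the order is $k$. By (A3), we can choose $b_i=o(r_i)$ with $b_i\lambda_i/r_i^{k+1}\to1$. Summing \eqref{taylor} for $\nabla_1f$, we obtain
\begin{equation*}
F_i(x_i+hb_ie_1)-F_i(x_i)\to h\rho(X),\quad\mbox{where }\rho:=D_1S_f(D)H .
\end{equation*}
The right-hand side of \eqref{vdc} thus tends to $\E|J^{-1}\sum_h\ee(h\rho(X))|^2$. As $J\to\infty$, this tends to $\P(\rho(X)\in\Z)$, which is zero by nondegeneracy.

For smaller orders we use downward induction. Take $b_i=1$ and expand the square in \eqref{vdc}. Each off-diagonal term involves a difference of $f$ along a nonzero multiple of $e_1$, whose order is larger by one, so it tends to zero. The diagonal terms contribute $1/J$.
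\end{proof}

In both cases $\xi\in\HH_m$. Let $a\in\HH_m/\HH_{m-1}$ be its class, which is unchanged by translations. This class is uniform if $c=0$ and equals $a(X)$ if $c=1$. Call $a$ \emph{generic} if $f\cdot a$ is irrational for every integer $f$ of order $m$. The class of $\xi$ is almost surely generic. When $c=0$ this holds because $\HH_m$ is connected, and when $c=1$ it holds by nondegeneracy.

\begin{lemma}
\label{subsequence}
Every subsequence has a further subsequence along which
\begin{equation*}
\big(X,\ \xi_i,\ s_i(x_i+\cdot),\ w_i(x_i+\cdot)\big)
\end{equation*}
converges in law, the last entry being taken modulo affine functions. The limit $(X,\xi,\sigma,w)$ is stationary under translation of its last three entries, and
\begin{equation}
\label{state}
\sigma\mbox{ is recurrent},\quad\Delta^1w=\sigma,\quad\nabla^2(w+\xi)\equiv0\!\!\pmod1,\quad\E|\nabla^2w(0)|^2<\infty .
\end{equation}
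\end{lemma}

\begin{proof}
Tightness and the moment bound follow from \eqref{hessian}, and stationarity follows from the approximate shift invariance of $x_i$. The other three properties are closed conditions, and hold on any fixed finite set for large $i$.
\end{proof}

\section{Convergence}
\label{convergence}

We now show that the density of a limit is determined by the top-order part of the phase. Suppose first that $m\geq3$. For $a\in\HH_m/\HH_{m-1}$, an \emph{$a$-state} is a stationary ergodic law of triples $(\xi,\sigma,w)$ satisfying \eqref{state} and $\xi\in a$. Its \emph{density} is $\E\sigma(0)$.

\begin{lemma}
\label{unique}
If $m\geq3$ and $a$ is generic, then all $a$-states have the same density $Z_m(a)$.
\end{lemma}

\begin{proof}
We first check that $\xi$ is uniform on $a$ in any $a$-state. Let $f$ be an integer operator of order $j<m$. For each $\xi\in a$, the function $t\mapsto f\xi(te_1)$ is a polynomial of degree $m-j$ modulo one. Its top difference is $(\nabla_1^{m-j}f)\cdot a$, which is irrational. By Weyl's theorem \cite{Weyl}, it is equidistributed, and stationarity gives $\E\,\ee(f\cdot\xi)=0$. The remaining characters are constant on $a$.

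Let $(\xi,\sigma,w)$ and $(\xi',\sigma',w')$ be $a$-states, and let $A$ and $A'$ be the mean Hessians of $w$ and $w'$. Their densities are $\trace A$ and $\trace A'$. Suppose the first is larger, and write
\begin{equation*}
A-A'=B+\delta I,\quad\mbox{with }\trace B=0\mbox{ and }\delta>0 .
\end{equation*}
The quadratic $q(x):=\frac12x^tBx$ is harmonic, and it reduces to an element of $\HH_{m-1}$ because $m\geq3$. So $\xi+q$ and $\xi'$ have the same law, and we can couple the two states with $\xi'=\xi+q$. Under this coupling,
\begin{equation*}
v:=w-w'-q
\end{equation*}
has integer Hessian. After subtracting an affine function it is integer-valued, and it satisfies $\Delta^1v=\sigma-\sigma'\leq2d-1-\sigma'$.

By Lemma \ref{growth}, there are affine functions $l_L$ with $v-l_L=\frac\delta2|x|^2+o(L^2)$ on $B_{L+1}$. We may round their coefficients to integers at a cost of $O(L)$. For large $L$, the function $v-l_L$ is then smaller at the origin than on the boundary of $\Z^d\cap B_L$. This contradicts Proposition \ref{minimum}.
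\end{proof}

When $m=2$, the Hessian of the phase is constant on bounded windows, and we must pass to the larger scale on which it varies. Let $\mathbb M$ be the torus of traceless symmetric matrices modulo the integer ones. A traceless symmetric $3$-tensor $\Theta$ defines an action $M\mapsto M+\Theta y$ of $y\in\R^d$ on $\mathbb M$. Call $\Theta$ \emph{generic} if this action is uniquely ergodic.

A \emph{$\Theta$-state} is a law of pairs $(M,W)$, with $M\in\mathbb M$ and $W\in C(\R^d)$ taken modulo affine functions, that has three properties. It is stationary and ergodic under $(M,W)\mapsto(M+\Theta y,W(y+\cdot))$. The Hessian $D^2W$ has a finite second moment. Finally,
\begin{equation}
\label{cubic}
V(y):=\tfrac12y^tMy+\tfrac16\Theta(y,y,y)+W(y)
\end{equation}
is almost surely a solution, a condition that does not depend on the representative of $M$. The \emph{density} of the state is $\E\Delta W$.

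\begin{lemma}
\label{unique2}
If $\Theta$ is generic, then all $\Theta$-states have the same density $Z_2(\Theta)$. Moreover, $Z_2(t\Theta)=Z_2(\Theta)$ for $t>0$.
\end{lemma}

\begin{proof}
Suppose two states have mean Hessians with $A-A'=B+\delta I$, where $\trace B=0$ and $\delta>0$. In both states $M$ is uniform, so we can couple them with $M'=M+B$. By Lemma \ref{growth}, $V-V'=\frac\delta2|y|^2+o(L^2)$ on $B_L$, up to an affine function. This contradicts Proposition \ref{compare}. Replacing $W$ by $t^{-2}W(ty)$ turns a $\Theta$-state into a $t\Theta$-state of the same density.
\end{proof}

We can now prove convergence for every admissible sequence.

\begin{theorem}
\label{converge}
For an admissible sequence of degree $m$, the functions $s_i(r_ix)$ converge weakly-$*$ in $L^\infty(U)$. The limit is
\begin{equation*}
\begin{cases}
Z_2(D^3H(x))&\mbox{if }m=2,\\
Z_m(a(x))&\mbox{if }m\geq3\mbox{ and }c=1,\\
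\zeta_m:=\int_{\HH_m/\HH_{m-1}}Z_m(a)\,da&\mbox{if }m\geq3\mbox{ and }c=0.
\end{cases}
\end{equation*}
\end{theorem}

\begin{proof}
Since $\int\varphi(x)s_i(r_ix)\,dx=\E s_i(x_i)$, it is enough to identify the limit of this expectation along a subsequence of any given subsequence.

If $m\geq3$, take a limit from Lemma \ref{subsequence} and decompose it into ergodic components. The pair $(X,a)$ is invariant, so almost every component is an $a$-state for a generic $a$. Lemma \ref{unique} gives $\E[\sigma(0)\mid X,a]=Z_m(a)$. Thus $Z_m(a)$ is almost surely defined, it is measurable, and $\E s_i(x_i)\to\E Z_m(a)$. Lemma \ref{phase} gives the law of $a$.

Suppose $m=2$. Set $\ell_i:=r_i^3/\lambda_i$, so that $\ell_i\to\infty$ and $\ell_i=o(r_i)$. Let $\Theta:=D^3H(X)$ and $M_i:=\nabla^2g_i(x_i)$. By \eqref{taylor}, the third differences of $g_i$ within distance $O(\ell_i)$ of $x_i$ are $\ell_i^{-1}(\Theta+o(1))$. Hence, modulo affine functions and locally uniformly in $y$,
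\begin{equation*}
\ell_i^{-2}g_i(x_i+\ell_iy)=\tfrac12y^tM_iy+\tfrac16\Theta(y,y,y)+o(1).
\end{equation*}
The functions $W_i(y):=\ell_i^{-2}w_i(x_i+\ell_iy)$ are tight modulo affine functions, by \eqref{hessian}, the Poincar\'e inequality and Proposition \ref{facts}(3). Pass to a limit $(X,M,W)$ in law, with $M_i$ reduced to $\mathbb M$.

Shifting $x_i$ by $\lfloor\ell_iy\rceil$ shows that this limit is stationary, and \eqref{hessian} bounds the second moment of $D^2W$. We may subtract from $u_i(x_i+\cdot)$ a polynomial \eqref{integer} and an integer affine function without changing its Laplacian. Doing so, and using Skorokhod's representation, we see that \eqref{cubic} is almost surely a solution. Summation by parts against a test function of $y$ gives $\E s_i(x_i)\to\E\Delta W$.

A nontrivial character of $\mathbb M$ corresponds to a quadratic form $S$ not divisible by $|z|^2$. Along the direction $e_1$ it rotates at speed $D_1S(D)H(X)$, which is almost surely nonzero. So $\Theta$ is almost surely generic. The ergodic decomposition and Lemma \ref{unique2} now give $\E\Delta W=\E Z_2(D^3H(X))$.
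\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, except for {\rm(3)}]
By Lemma \ref{examples}, $s_n$ is admissible at the scale $r=n^\alpha$, with $\lambda=r^\kappa$. Theorem \ref{converge} gives the convergence and (2). For $2<\kappa<3$ the limit is $Z_2(D^3\Phi(x))$, which is homogeneous of degree zero by Lemma \ref{unique2}.

Finally, let $\ep_i\to0$. By the theorem of \cite{PS}, we can choose $n_i$ so large that, with $r_i:=\ep_in_i^{1/d}$, the difference $s_{n_i}(r_ix)-s_\infty(\ep_ix)$ tends weakly-$*$ to zero and $\ep_i^dr_i\to\infty$. Then $\lambda_i=\ep_i^{-d}r_i^2$, so the sequence is admissible of degree two. Therefore $s_\infty(\ep_ix)$ converges to the same limit.
\end{proof}

\section{Convergence to the critical state}
\label{criticality}

Fix a function $\psi$ of configurations that depends only on the heights in a cube $Q$ and satisfies $|\psi|\leq1$. For a configuration $\sigma$ on $\Lambda$, let $\bar\psi(\sigma)$ be the average of $\psi(\sigma(x+\cdot))$ over all $x$ with $x+Q\subseteq\Lambda$. Let $\P_\Lambda$ be the uniform measure on the recurrent configurations on $\Lambda$.

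\subsection{Counting recurrent configurations}

We show that atypical values of $\bar\psi$ are exponentially rare. A \emph{wired tree} of $\Lambda$ is a spanning tree of the graph in which $\Z^d\setminus\Lambda$ is identified to a single root. We use two known facts.

\begin{proposition}[\cite{Pemantle,BLPS}]
\label{forest}
Along any exhaustion of $\Z^d$, the uniform wired tree converges locally in law to the wired spanning forest. Almost surely, deleting any edge of this forest cuts off a finite set.
\end{proposition}

\begin{proposition}[{\cite[Theorem 3.1]{Pemantle-Peres}}]
\label{concentration}
Let $T$ be the uniform wired tree of $\Lambda$, and let $F$ be a function of edge sets that changes by at most one when one edge is added or removed. Then $\P(|F(T)-\E F(T)|>t)\leq2\exp(-t^2/8|\Lambda|)$.
\end{proposition}

The heights are not a Lipschitz function of the tree under the burning bijection, so Proposition \ref{concentration} does not apply to $\bar\psi$ directly. We use a different bijection for each position of the window, which gives information only about expectations. The bijections combine the two-phase burning of \cite{Majumdar-Dhar,Priezzhev,Jarai-Werning} with edge-by-edge exploration as in \cite{Cori-LeBorgne}.

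\begin{lemma}
\label{condition}
For every $\ep>0$ there is a $\delta>0$ such that the following holds for large $L$. If $E\subseteq\Lambda$ and $\tau:E\to\{0,\dots,2d-1\}$ satisfy $|E|\leq\delta|\Lambda|$ and $\P_\Lambda(\sigma|_E=\tau)\geq e^{-\delta|\Lambda|}$, then
\begin{equation*}
\big|\E_\Lambda[\bar\psi(\sigma)\mid\sigma|_E=\tau]-\mu(\psi)\big|\leq\ep .
\end{equation*}
\end{lemma}

\begin{proof}
\emph{Step 1: bijections.} Initially the sites outside $\Lambda$ are burnt. A site $z\in E$ burns as soon as $2d-\tau(z)$ of its neighbors have burnt. At each step we \emph{test} an untested edge from a burnt site to an unburnt site $y\in\Lambda\setminus E$, and $y$ either burns or does not. The edge is chosen by some rule depending on the history. We stop when no such edge remains, and call the history \emph{complete} if all of $\Lambda$ has burnt.

A stable configuration $\sigma$ with $\sigma|_E=\tau$ produces a history, in which $y$ burns at its $(2d-\sigma(y))$th test. If the history is incomplete, the unburnt set shows that $\sigma$ is not recurrent. If it is complete, then $\sigma$ is recurrent, as we see by considering the first site of any set $F$ to burn. Every complete history arises from exactly one $\sigma$.

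A map $t$ assigning a neighboring \emph{parent} to each $y\in\Lambda\setminus E$ also produces a history, in which $y$ burns when the edge from its parent is tested. Every complete history arises from exactly one $t$. Whether $t$ produces a complete history does not depend on the rule, since the final burnt set is the closure of $\Z^d\setminus\Lambda$ under monotone operations. Let $\mathcal T$ be the set of maps that do.

Every rule therefore gives a bijection from the recurrent $\sigma$ with $\sigma|_E=\tau$ onto the \emph{same} set $\mathcal T$. For $E=\emptyset$, this is the set of all wired trees. In general, fix a reference rule, and extend each $t\in\mathcal T$ to a wired tree by giving each $z\in E$ a parent that burnt before it. This identifies $\mathcal T$ with a set of wired trees of probability $\P_\Lambda(\sigma|_E=\tau)$.

\emph{Step 2: one window.} Choose $R$ with $Q\subseteq[-R,R]^d$. Call $x$ \emph{good} if the cube $x+[-R-1,R+1]^d$ lies in $\Lambda\setminus E$. For such an $x$, use the following rule: test an edge into $x+Q$ only if no other edge is available, and break ties lexicographically.

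Given $T\in\mathcal T$, let $\Omega$ consist of $x+Q$ and all of its descendants. Let $\chi_x(T)$ be $0$ if $\Omega\subseteq x+[-R,R]^d$, and $1$ otherwise. Note that $\chi_x=0$ exactly when each tree edge incident to $x+Q$ cuts off a subset of $x+[-R,R]^d$. So $\chi_x$ depends only on the undirected edges in $x+[-R-1,R+1]^d$. When $\chi_x=0$, these edges also determine $\Omega$ and the parents of its sites.

Suppose $\chi_x=0$, and consider the moment when an edge into $x+Q$ is first tested. No site of $\Omega$ has burnt. Every other site has burnt, by induction along the reference order: a site outside $\Omega\cup E$ has its parent outside $\Omega$, and a site of $E$ has no neighbor in $\Omega$. All edges from the burnt set into $\Omega\setminus(x+Q)$ have been tested. The rest of the history, and with it the heights on $x+Q$, is thus determined by $\Omega$ and the parents of its sites.

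Let $\Psi_x(T)$ be the resulting value of $\psi(\sigma(x+\cdot))$, and set $\Psi_x:=0$ when $\chi_x=1$. Then $\Psi_x$ and $\chi_x$ are translates of local functions that do not depend on $\Lambda$, $E$ or $\tau$. For every good $x$,
\begin{equation}
\label{window}
\big|\E_\Lambda[\psi(\sigma(x+\cdot))\mid\sigma|_E=\tau]-\E[\Psi_x(T)\mid T\in\mathcal T]\big|\leq\E[\chi_x(T)\mid T\in\mathcal T],
\end{equation}
where $T$ is the uniform wired tree.

\emph{Step 3: averaging.} By Proposition \ref{forest}, we can fix $R$ so that $\chi_0$ has mean at most $\ep$ in the wired forest. Taking $E=\emptyset$ in \eqref{window} and letting the cube exhaust $\Z^d$ shows that the mean of $\Psi_0$ is within $\ep$ of $\mu(\psi)$.

Let $\bar\Psi$ and $\bar\chi$ be the averages over all $x$ with $x+[-R-1,R+1]^d\subseteq\Lambda$. One edge changes them by $O(1/|\Lambda|)$. By Propositions \ref{forest} and \ref{concentration}, there is a $c_1>0$ such that, for large $L$,
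\begin{equation*}
\P\big(\bar\chi>3\ep\mbox{ or }|\bar\Psi-\mu(\psi)|>3\ep\big)\leq4e^{-c_1|\Lambda|}.
\end{equation*}
Choose $\delta\leq\min\{c_1/2,\ \ep(2R+3)^{-d}\}$. Then this event still has probability $o(1)$ given $T\in\mathcal T$, and all but a fraction $\ep+o(1)$ of the sites are good. Averaging \eqref{window} proves the lemma with a fixed multiple of $\ep$ in place of $\ep$.
\end{proof}

Sampling the configuration at random places turns this into a large deviation bound.

\begin{lemma}
\label{deviation}
For every $\ep>0$ there is a $c_2>0$ such that, for large $L$,
\begin{equation*}
\P_\Lambda\big(|\bar\psi(\sigma)-\mu(\psi)|>\ep\big)\leq e^{-c_2|\Lambda|}.
\end{equation*}
\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{condition} with $\ep/3$ in place of $\ep$. Choose $\gamma>0$ with $\gamma|Q|\log(2d)\leq\delta/2$, and set $J:=\lfloor\gamma|\Lambda|\rfloor$. Let $y_1,\dots,y_J$ be uniform among the $y$ with $y+Q\subseteq\Lambda$, independent of each other and of $\sigma$. Set $Y_j:=\psi(\sigma(y_j+\cdot))$, and let $\mathcal F_j$ record the first $j$ positions and the heights in their windows. Then
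\begin{equation*}
\E[Y_{j+1}\mid\mathcal F_j]=\E[\bar\psi(\sigma)\mid\mathcal F_j].
\end{equation*}
Given the positions, the $J$ windows can show at most $e^{\delta|\Lambda|/2}$ patterns. Outside an event of probability $e^{-\delta|\Lambda|/2}$, the pattern they show therefore has probability at least $e^{-\delta|\Lambda|}$, and so do its restrictions. In that case, Lemma \ref{condition} puts every $\E[Y_{j+1}\mid\mathcal F_j]$ within $\ep/3$ of $\mu(\psi)$.

By Azuma's inequality, $J^{-1}\sum_jY_j$ is within $\ep/3$ of the average of these conditional expectations. By Hoeffding's inequality, applied given $\sigma$, it is also within $\ep/3$ of $\bar\psi(\sigma)$. Each of these two statements fails with probability at most $2e^{-\ep^2J/72}$.
\end{proof}

\begin{lemma}
\label{support}
Every recurrent pattern on a cube $Q$ has positive probability under $\mu$.
\end{lemma}

\begin{proof}
The lexicographic rule on $Q$ associates a wired tree of $Q$ to the pattern. Suppose the edges of $T$ incident to $Q$ are exactly the edges of this tree. Then $\Omega=Q$ in Step 2 of Lemma \ref{condition}, and the pattern occurs on $Q$. Any wired tree of a larger cube can be modified to have this property: replace its edges incident to $Q$, and reconnect it within the shell surrounding $Q$. The modification is boundedly many to one, so the probability is bounded below uniformly in the larger cube.
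\end{proof}

\subsection{The phase determines the statistics}

With $C_0$ as in Lemma \ref{quadratic}, define for each recurrent $\tau$ on $\Lambda$ the closed set
\begin{equation*}
\KK_\tau:=\{-w\bmod1\mid w:\bar\Lambda\to\R,\ \Delta^1w=\tau\mbox{ in }\Lambda,\ \osc w\leq C_0L^2\}\subseteq\HH(\Lambda).
\end{equation*}
It is invariant under adding constants. In the setting of Section \ref{subsequences}, Lemma \ref{quadratic} shows that for large $i$,
\begin{equation}
\label{member}
\xi_i|_{\bar\Lambda}\in\KK_\tau,\quad\mbox{where }\tau=s_i(x_i+\cdot)|_\Lambda .
\end{equation}

\begin{lemma}
\label{small}
Fix $\ep>0$, and let $\KK$ be the union of the sets $\KK_\tau$ with $|\bar\psi(\tau)-\mu(\psi)|>\ep$. For large $L$, the closed set $\KK$ has Haar measure at most $\ep$ in $\HH(\Lambda)$.
\end{lemma}

\begin{proof}
The restriction $\HH(\Lambda)\to\T^{\partial\Lambda}$ is onto. The order of its kernel is the determinant of the Dirichlet Laplacian of $\Lambda$. By the matrix-tree theorem, this is the number $N_\Lambda$ of wired trees, and hence of recurrent configurations.

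A function $w$ in the definition of $\KK_\tau$ is determined by its real boundary values. Given their reductions modulo one, these have at most $(2C_0L^2+1)^{|\partial\Lambda|}$ lifts, up to an integer constant. So $\KK_\tau$ has at most this many points in each fiber, and its measure is at most $(2C_0L^2+1)^{|\partial\Lambda|}/N_\Lambda$. By Lemma \ref{deviation}, the measure of $\KK$ is at most
\begin{equation*}
(2C_0L^2+1)^{2dL^{d-1}}e^{-c_2L^d},
\end{equation*}
which tends to zero.
\end{proof}

For phases of bounded degree, the same boundary count works in the other direction.

\begin{lemma}
\label{few}
For each $m$ and $L\geq2$, at most $\exp(C_mL^{d-1}\log L)$ of the sets $\KK_\tau$ contain the restriction of an element of $\HH_m$.
\end{lemma}

\begin{proof}
We can choose $L^{O(1)}$ real harmonic polynomials so that every element of $\HH_m$ is within $1/(8d)$ of one of them on $\bar\Lambda$, modulo one. If $\KK_\tau$ meets $\HH_m$, with witness $w$, then $w+P$ is within $1/(8d)$ of an integer function $v$ for one of these polynomials $P$. By integrality, $\Delta^1v=\tau$.

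Given $P$, there are at most $(2C_0L^2+3)^{|\partial\Lambda|}$ possibilities for $v|_{\partial\Lambda}$ modulo constants. By Proposition \ref{minimum}, two integer functions with recurrent Laplacians and equal boundary values coincide. So these data determine $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical} and of Theorem \ref{main}{\rm(3)}]
Fix $\psi$ and $\ep$. Choose $L$ as in Lemma \ref{small}, and then $k_0$ so that $\HH_{k_0}\to\HH(\Lambda)$ is onto. Consider any admissible sequence with $k\geq k_0$ and any density $\varphi$. By Lemma \ref{phase}, $\xi_i|_{\bar\Lambda}$ converges in law to Haar measure on $\HH(\Lambda)$. Since $\KK$ is closed,
\begin{equation*}
\limsup_{i\to\infty}\P(\xi_i|_{\bar\Lambda}\in\KK)\leq\ep .
\end{equation*}
Combining this with \eqref{member} and the approximate shift invariance of $x_i$, we obtain
\begin{equation}
\label{final}
\limsup_{i\to\infty}\big|\E\psi(s_i(x_i+\cdot))-\mu(\psi)\big|\leq3\ep .
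\end{equation}
For $s_n$ at the scale $n^\alpha$ we have $k=\lceil\kappa\rceil-1$, which tends to infinity as $\alpha\to0$. The bound \eqref{final} is uniform in $\varphi$, so taking $\psi(\sigma)=\sigma(0)/2d$ proves Theorem \ref{main}(3). Approximating the uniform density on $(-1,1)^d$ in $L^1$ by densities $\varphi$ proves the first claim of Theorem \ref{critical}.

Now fix $\alpha$, set $m:=\lfloor\kappa\rfloor$, and let $\nu$ be a limit point of $\EE_{n^\alpha}(s_n)$. By the same approximation, $\nu$ is a limit in total variation of laws of $\sigma$ from Lemma \ref{subsequence}. Under each of these, $\xi\in\HH_m$ and \eqref{member} holds in the limit. Lemma \ref{few} shows that $\nu$ charges at most $\exp(C_mL^{d-1}\log L)$ patterns on $\Lambda$, so it has zero entropy.

There are at least $d^{|\Lambda|}$ recurrent patterns on $\Lambda$, because every stable configuration with all heights at least $d$ is recurrent. By Lemma \ref{support}, $\mu$ charges all of them. Hence $\nu\neq\mu$.

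Finally, $\nabla^\beta G$ is summable when $|\beta|\geq3$. The identity $\xi_i\equiv G*\sigma_i(x_i+\cdot)$ therefore passes to the limit in the form
\begin{equation*}
\nabla^\beta\xi\equiv(\nabla^\beta G)*\sigma\pmod1\quad\mbox{for }|\beta|\geq3 .
\end{equation*}
The left-hand side vanishes for $|\beta|=m+1$. If $m\geq3$, then $\nabla_1^m\xi$ is almost surely irrational. So, $\nu$-almost surely, $m$ is the least integer $j\geq2$ such that $(\nabla^\beta G)*\sigma$ is integer-valued for all $|\beta|=j+1$. This proves mutual singularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{driven}]
Fix $\psi$, $\ep$ and $L$ as in Lemma \ref{small}. Let $X$ have a smooth density supported in $(-1,1)^d\setminus\{0\}$, and set $x:=\lfloor rX\rceil$. Independently, choose $n$ uniformly from $\{1,\dots,N\}$ and $t$ uniformly from $\T$. Let $s$ be the stabilization of $\eta_N+n\delta_0$. When $n\geq\sqrt N$ and $N$ is large, Lemma \ref{examples} and the monotonicity of the odometer show that all of $x+\Lambda$ has toppled. Then $\tau:=s(x+\cdot)|_\Lambda$ is recurrent.

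Let $\mathcal G$ be the Green's operator of $\Z^d$ or of $\square_r$, as appropriate. The odometer $\mathcal G(\eta_N+n\delta_0-s)$ is integer-valued, so
\begin{equation*}
\xi:=t+\mathcal Gs(x+\cdot)\equiv t+\mathcal G\eta_N(x+\cdot)+n\,\mathcal G\delta_0(x+\cdot)\pmod1 .
\end{equation*}
Lemma \ref{quadratic} gives $\xi|_{\bar\Lambda}\in\KK_\tau$ for large $N$. In the box, we apply it with $h=G*s-\mathcal Gs$. This function is harmonic and has oscillation $O(r^2)$, so its third differences near $x$ are $O(1/r)$.

We claim that $\xi|_{\bar\Lambda}$ converges in law to Haar measure. Let $f$ define a nontrivial character of $\HH(\Lambda)$. By Lemma \ref{onto}, it has finite order $j$. If $j=0$, averaging over $t$ gives $\E\,\ee(f\cdot\xi)=0$. If $j\geq1$, then Proposition \ref{facts} and \eqref{symbol} give
\begin{equation*}
\theta:=(f\mathcal G\delta_0)(x)=r^{2-d-j}\big(S_f(D)H(X)+o(1)\big),
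\end{equation*}
where $H$ is $\Phi$ or $\Phi_\square$. Almost surely $S_f(D)H(X)\neq0$, so that $\theta\to0$ and $N|\theta|\to\infty$. Summing the geometric series, we find that $|N^{-1}\sum_n\ee(n\theta)|\to0$. The term involving $\eta_N$ does not depend on $n$, and the claim follows.

By Lemma \ref{small}, $\limsup\E|\bar\psi(\tau)-\mu(\psi)|\leq3\ep$. Letting the density of $X$ approach the uniform one, we obtain
\begin{equation*}
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\big|\EE_r(s)(\psi)-\mu(\psi)\big|\leq3\ep .
\end{equation*}
Since $\psi$ and $\ep$ are arbitrary, the theorem follows.
\end{proof}

\begin{remark}
\label{sharp}
By Lemma \ref{examples}, the configurations $\Stab_r(\lfloor r^p\rfloor\delta_0)$ with $p>d$ are admissible, with $\kappa=p+2-d$. Theorem \ref{converge} and the proof of Theorem \ref{critical} apply to them unchanged. Their densities converge, to the same constant $\zeta_m$ when $3\leq m<\kappa<m+1$. Their statistics approach $\mu$ as $p\to\infty$, but have zero entropy in the limit for each fixed $p$. So no fixed power of $r$ brings the centrally driven box from the empty configuration to the critical state.

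The average over $n$ in Theorem \ref{driven} cannot be dropped either. By Dirichlet's approximation theorem, for each $r$ there are arbitrarily large $n$ with $nG$ within $1/r$ of an integer everywhere on $\square_r$. Along such values the phase tends to zero, and Lemma \ref{few} shows that $\EE_r(s_n)$ stays away from $\mu$.
\end{remark}

\begin{remark}
For fixed $\alpha$, we have proved convergence of the density but not of the full empirical measure. The latter would follow if all $a$-states, and all lattice approximations of $\Theta$-states, had the same pattern frequencies. We do not know whether they do, nor the value of any $\zeta_m$.
\end{remark}

\end{document}
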